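\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cory}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{ex}[theo]{Example}
\newenvironment{proclama}[1]{\par\medskip\noindent{\bf #1}\ \itshape}{\par\medskip}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Cr}{\mathbf{Cr}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
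\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Id}{Id}

\title{Polynomial equations for simple curves\\ and intersection numbers on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Turaev and Chas asked for algebraic characterizations of simple curves on a surface. We prove that the powers of simple curves form an algebraic set: there is one finite dimensional representation of the fundamental group, and one polynomial in its matrix entries, which vanishes exactly on these elements. For every $k$, the same holds for the powers of curves with at most $k$ self-intersections, and for the powers of pairs of curves with at most $k$ intersections. The proof gives two further results. Goldman's theorem that disjoint curves have Poisson commuting invariant functions has a converse for $\GL_8$, with no simplicity hypothesis. Traces in $\SL_{12}$ separate the conjugacy classes of free groups and of surface groups. Consequently, non-simplicity and non-conjugacy are detected in finite quotients of polynomial order, and powers of simple curves are recognized by a randomized algorithm that reads the word once and uses logarithmic memory.
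\end{abstract}

{\renewcommand{\thefootnote}{}
\footnotetext{\emph{Mathematics Subject Classification:} Primary 57K20, Secondary 17B62, 20E26.}
\footnotetext{\emph{Key words and phrases:} surfaces, simple curves, Goldman bracket, trace functions.}}

\section{Introduction}

A closed curve on an oriented surface determines a function on the representations of the fundamental group in $\GL_n$, the trace of its holonomy. Goldman \cite{G2} computed the Poisson brackets of these functions and obtained from them a Lie bracket on linear combinations of curves. Turaev \cite{T} added a cobracket and asked whether its vanishing characterizes the powers of simple curves. Chas \cite{Ch} described both operations in terms of cyclic words, found that the answer is no, and proposed a characterization by the bracket instead. Behind these questions lies a general one: to what extent are simplicity and disjointness algebraic conditions?

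Here we show that they are algebraic in the literal sense:
\begin{itemize}
\item in a suitable linear representation of the fundamental group, the powers of simple curves are the solutions of one polynomial equation. The same is true of each bound on the number of intersections or self-intersections.
\end{itemize}

Throughout, $\Sigma$ is a compact connected oriented surface of negative Euler characteristic, with or without boundary, and $\pi$ is its fundamental group. Each $a\ne1$ in $\pi$ is a positive power of a unique element $a_0$ which is not a proper power. We write $\iota(a,b)$ for the minimal number of intersection points of $a_0$ and $b_0$, and $s(a)$ for the minimal number of self-intersection points of $a_0$. Thus $\iota(a,a)=2s(a)$. Both numbers are taken to be zero when an argument is trivial.

\begin{proclama}{Theorem \ref{main}}
For each $k\ge0$ there are a representation $\Phi\colon\pi\to\GL_d(\R)$ and a real polynomial $P$ in the entries of two $d\times d$ matrices such that, for all $a,b\in\pi$,
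$$\iota(a,b)\le k\quad\text{if and only if}\quad P(\Phi(a),\Phi(b))=0.$$
For a given surface, $d$ is bounded by a polynomial in $k$.
\end{proclama}

The point is that $\Phi$ and $P$ do not depend on the curves or on their lengths. The earlier characterizations take place in infinite dimensional spaces. Turaev and Viro \cite{TV} read intersection numbers from formal sums of double cosets, and Cahn \cite{Ca} from sums of chord diagrams. Chas and Krongold \cite{CK1,CK2} and Chas and Gadgil \cite{CG} use brackets and cobrackets of powers; see also \cite{CKa}. The characterization conjectured in \cite{Ch} was proved in \cite{APPR}. Boggi \cite{Bo} uses the homology of an infinite tower of finite covers. These results do not descend to a fixed dimension by taking traces, because in every rank the polynomial identities of matrices annihilate non-zero combinations of curves \cite{DK}. A bracket of long curves has many terms, and one has to exclude that their traces add up to zero.

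When one of the two curves is simple, Goldman \cite{G2} excluded this in rank two, using Kerckhoff's convexity theorem \cite{Ke}. For general curves rank two is not enough (Example~\ref{pants}). We find a substitute for convexity, built from two hyperbolic metrics at once, in which all intersection points contribute with the same sign. It shows that
\begin{itemize}
\item in rank eight, Poisson commutativity is equivalent to disjointness for all pairs of curves.
\end{itemize}

\begin{proclama}{Theorem \ref{converse}}
Let $n\ge8$. Two elements $a,b\in\pi$ have disjoint free homotopy representatives if and only if the functions $\tr a^i$ and $\tr b^j$ on $\Hom(\pi,\GL_n(\C))$ Poisson commute for $1\le i,j\le 8$.
\end{proclama}

To count intersection points one must also tell them apart by traces. Horowitz \cite{H} found non-conjugate words which have the same trace in every representation in $\SL_2$. Whether such pairs exist in every rank was studied by Lawton, Louder and McReynolds \cite{LLM}, and we know of no earlier answer. We show that
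\begin{itemize}
\item in a free group or an orientable surface group, two elements with the same trace in every representation in $\SL_{12}(\C)$ are conjugate (Theorem~\ref{traces}).
\end{itemize}

Polynomial equations can be reduced modulo a prime. This has the following consequences.
\begin{itemize}
\item A word of length $L$ which is not a power of a simple curve is separated from all such powers in a finite quotient of order polynomial in $L$. Non-conjugate words remain non-conjugate in a quotient of polynomial order (Theorem~\ref{quotients}).
\item Powers of simple curves, and pairs of disjoint curves, are recognized by a randomized algorithm which reads the words once and keeps $O(\log L)$ bits (Theorem~\ref{algorithm}).
\end{itemize}
For comparison, the algorithms of \cite{BS,CL,Ch}, and the faster ones of \cite{DL,Du}, are deterministic and work with the whole word in memory.

Section~\ref{crossings} defines crossings and a twisted intersection number. In Section~\ref{positive} we construct the pairing without cancellation and show that it is a limit of Poisson brackets. In Section~\ref{words} we prove that traces distinguish cyclic words, and hence crossings. Section~\ref{equations} combines these two facts in a Hankel determinant, which is the polynomial $P$. Section~\ref{applications} contains the applications and some open problems. Appendix~\ref{local} recalls what we need of homology with local coefficients.

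Several ingredients are borrowed. The twisted intersection number is the double coset invariant of \cite{TV} evaluated in a representation. The sign in Lemma~\ref{sign} is that of the sine of an intersection angle, as in Wolpert's formula for second derivatives of length \cite{W}. Section~\ref{words} rests on a reconstruction theorem of Gr\"unbaum and Moore \cite{GM}, and Lemma~\ref{zigzag} follows the broken geodesic argument of \cite{CG}.

\section{Crossings and twisted intersection numbers}\label{crossings}

\subsection{Crossings}

Hyperbolic metrics on $\Sigma$ will have geodesic boundary, of any length. Such a metric and the orientation embed $\pi$ in $\PSL_2(\R)$. Each $a\ne1$ has a translation length $\ell(a)$ and an oriented axis $A_a$, whose stabilizer in $\pi$ is $\pa{a_0}$.

\begin{defi}
A \emph{crossing} of two non-trivial elements $a,b$ is a double coset $\pa{a}g\pa{b}$ such that $A_a$ and $gA_b$ meet transversally. We denote it by any of its representatives $g$, and we write $\eps(g)=\pm1$ for the sign of the intersection. The set of crossings is $\Cr(a,b)$. It is empty by convention if $a$ or $b$ is trivial.
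\end{defi}

The following facts are standard. The set $\Cr(a,b)$ is finite. The crossings and their signs depend only on the cyclic order of the endpoints of the axes, and so do not depend on the metric. The natural map $\Cr(a,b)\to\Cr(a_0,b_0)$ is onto. Since geodesics intersect minimally, $\Cr(a_0,b_0)$ has $\iota(a,b)$ elements. When $\Sigma$ has boundary, these elements correspond to the linked pairs of \cite{Ch}.

\subsection{Definition of the pairing}

An \emph{orthogonal module} is a finite dimensional vector space $E$ over a field of characteristic zero, with a linear action of $\pi$ which preserves a non-degenerate symmetric form $\pa{\ ,\ }$. If $x\in E$ is fixed by $a$ and $y\in E$ is fixed by $b$, put
$$I(a,x;b,y)=\sum_{g\in\Cr(a,b)}\eps(g)\,\pa{x,gy}.$$
A \emph{cocycle} is a map $c\colon\pi\to E$ with $c(gh)=c(g)+g\,c(h)$. In any module $E$, a vector $x$ fixed by $a$ defines a class $a\otimes x\in H_1(\Sigma;E)$, naturally in $E$. The next proposition is proved in Appendix~\ref{local}.

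\begin{prop}\label{homology}
Let $E$ be an orthogonal module.
\begin{enumerate}[(a)]
\item $H^1(\pi;E)$ is dual to $H_1(\Sigma;E)$, and a cocycle $c$ takes the value $\pa{x,c(a)}$ on $a\otimes x$.
\item There is an alternating form on $H_1(\Sigma;E)$ whose value on $a\otimes x$ and $b\otimes y$ is $I(a,x;b,y)$.
\item If the cocycles $c_1,\dots,c_q$ represent a basis of $H^1(\pi;E)$, there are constants $\omega_{\mu\nu}$ such that, for all $a,x,b,y$ as above,
$$I(a,x;b,y)=\sum_{\mu,\nu}\omega_{\mu\nu}\,\pa{x,c_\mu(a)}\,\pa{y,c_\nu(b)}.$$
\end{enumerate}
\end{prop}

Write $R_n=\Hom(\pi,\GL_n(\C))$, and let $\PP_n$ be the space of polynomials spanned by $T,T^2,\dots,T^n$. By the Cayley--Hamilton theorem, every polynomial in an invertible $n\times n$ matrix $M$ equals $F(M)$ for some $F\in\PP_n$. For $\rho\in R_n$, $F,G\in\PP_n$ and $g\in\Cr(a,b)$ put
\begin{equation}\label{tau}
\tau_g(\rho,F,G)=\tr\Bigl(F\bigl(\rho(a)\bigr)\,G\bigl(\rho(gbg^{-1})\bigr)\Bigr).
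\end{equation}
This depends only on the image of $g$ in $\Cr(a_0,b_0)$.

\begin{ex}
Let $\pi$ act on $\End(\C^n)$ by conjugation through $\rho$, and take the form $\tr(xy)$. Then $I\bigl(a,F(\rho(a));b,G(\rho(b))\bigr)=\sum_g\eps(g)\tau_g(\rho,F,G)$. Goldman's formula \cite{G2} for the Poisson bracket of trace functions reads
\begin{equation}\label{goldman}
\{\tr a^i,\tr b^j\}(\rho)=ij\sum_{g\in\Cr(a,b)}\eps(g)\,\tau_g(\rho,T^i,T^j).
\end{equation}
The right side is the trace under $\rho$ of the Goldman bracket $[a^i,b^j]$. The same formula gives the Poisson bracket when $\Sigma$ has boundary.
\end{ex}

\section{A pairing without cancellation}\label{positive}

In this section we fix $a,b\in\pi$ such that $\Cr(a,b)$ is not empty. The case $a=b$ is allowed. Our aim is to make all the terms of $I$ positive.

\subsection{Two hyperbolic metrics}

\begin{lem}\label{metrics}
There are hyperbolic metrics $h,h'$ on $\Sigma$ with $\ell_h(a)=2\ell_{h'}(a)$.
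\end{lem}
\begin{proof}
The length of $a$ is a continuous function on Teichm\"uller space, which is connected, so it suffices to see that this function is unbounded. If $\Sigma$ is closed, $a$ crosses some simple closed geodesic. If $\Sigma$ has boundary, $a$ crosses one of the arcs of a decomposition into right-angled hexagons. Let the length of that geodesic or arc tend to zero, and apply the collar lemma to $\Sigma$ or to its double.
\end{proof}

For even $m$, the space $\Sym^m(\C^2)$ is an irreducible representation of $\PSL_2$. It has an invariant non-degenerate symmetric form such that
$$\pa{u^m,v_1v_2\cdots v_m}=\det(u,v_1)\det(u,v_2)\cdots\det(u,v_m).$$
Choose $h,h'$ as in Lemma~\ref{metrics}. Let $V$ be $\Sym^2(\C^2)$, with $\pi$ acting through $h$, and let $W$ be $\Sym^4(\C^2)$, with $\pi$ acting through $h'$. Both are irreducible, because the images of $\pi$ are Zariski dense in $\PSL_2$. Their dimensions are $3$ and $5$. Put $U=V\otimes W$, an orthogonal module.

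For $u\ne1$ in $\pi$, let $u_+,u_-\in\R^2$ be expanding and contracting eigenvectors of $u$ for the metric $h$, with $\det(u_+,u_-)=1$. Define $u'_+,u'_-$ in the same way for $h'$. The element $a$ multiplies both $a_+^2\in V$ and $(a'_+)^4\in W$ by
$$\lambda=e^{\ell_h(a)}=e^{2\ell_{h'}(a)},$$
and it multiplies $a_-^2$ and $(a'_-)^4$ by $\lambda^{-1}$. Hence, among the vectors
$$x_+=a_+^2\otimes(a'_-)^4,\qquad x_-=a_-^2\otimes(a'_+)^4,\qquad y=b_+b_-\otimes(b'_+b'_-)^2$$
of $U$, the first two are fixed by $a$ and the third is fixed by $b$.

\begin{lem}\label{sign}
The numbers $\eps(g)\pa{x_+,gy}$, for $g\in\Cr(a,b)$, are real, non-zero and all of the same sign. The same is true of the numbers $\eps(g)\pa{x_-,gy}$.
\end{lem}
\begin{proof}
Letting $g$ act through any lifts to $\SL_2(\R)$, we have
$$\pa{x_\pm,gy}=\det(a_\pm,gb_+)\det(a_\pm,gb_-)\cdot\Bigl(\det(a'_\mp,gb'_+)\det(a'_\mp,gb'_-)\Bigr)^2.$$
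The square is positive, since crossing axes have no common endpoint. Write $a_\pm=p\,gb_++q\,gb_-$. The product of the first two determinants is then $-pq$. The group $\SL_2(\R)$ is transitive on bases of determinant one and preserves the orientation of the hyperbolic plane. So the sign of $pq$ records, by a rule independent of $g$, whether the endpoint $[a_\pm]$ of $A_a$ lies to the left or to the right of $gA_b$. Since the two axes cross, that side is also what $\eps(g)$ records.
\end{proof}

\begin{cory}\label{independent}
In $H_1(\Sigma;U)$, the classes $a\otimes x_+$ and $b\otimes y$ are linearly independent, and $a\otimes x_-\ne0$.
\end{cory}
\begin{proof}
By Lemma~\ref{sign}, $I(a,x_\pm;b,y)\ne0$. Apply Proposition~\ref{homology}(b).
\end{proof}

\subsection{Polynomials in the holonomy}

Using the forms, identify $U$ with each of the off-diagonal blocks $\Hom(V,W)$ and $\Hom(W,V)$ of $\End(V\oplus W)$. The trace pairing between these two blocks becomes the form of $U$. The vectors $x_+$ and $y$ are not polynomials in the block diagonal matrices of $a$ and $b$. We will obtain $y$ from a Jordan block, and $x_+$ by splitting a double eigenvalue.

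\begin{prop}\label{limit}
There are sequences $\rho_\nu\in R_8$ and $F_\nu,G_\nu\in\PP_8$ such that, for every $g\in\Cr(a,b)$, the sequence $\eps(g)\,\tau_g(\rho_\nu,F_\nu,G_\nu)$ converges to a positive real number.
\end{prop}
\begin{proof}
\emph{Step 1: an extension of $V$ by $W$.} By Corollary~\ref{independent} and Proposition~\ref{homology}(a), there is a cocycle $c\colon\pi\to U$ with
\begin{equation}\label{periods}
\pa{x_+,c(a)}=0,\qquad\pa{y,c(b)}\ne0.
\end{equation}
If $\Sigma$ is closed, we also require that the class of $c$ is not a multiple of the Poincar\'e dual of $a\otimes x_-$. This is possible because \eqref{periods} defines a non-empty open subset of a hyperplane of $H^1(\pi;U)$, a space of dimension at least $15|\chi(\Sigma)|$.

Regard $c$ as having values in $\nn=\Hom(V,W)$, and define a representation on $V\oplus W=\C^8$ by
$$\rho(g)=\begin{pmatrix}g_V&0\\ c(g)\,g_V&g_W\end{pmatrix},$$
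where $g_V$ and $g_W$ are the actions of $g$ on $V$ and $W$. Let $\gl$ be $\End(\C^8)$, with $\pi$ acting by conjugation through $\rho$. Then $\nn$ is a submodule of $\gl$, isomorphic to $U$.

\emph{Step 2: Jordan blocks.} Suppose that $\mu$ is a simple eigenvalue of both $g_V$ and $g_W$. Let $v\in V$ be an eigenvector and $w^*\in W^*$ an eigencovector for $\mu$. Then $\rho(g)$ is scalar on its two dimensional generalized $\mu$-eigenspace if and only if $v$ lifts to an eigenvector. This happens if and only if $c(g)v$ is in the image of $g_W-\mu$, that is, $w^*(c(g)v)=0$.

For $g=a$ and $\mu=\lambda$, take $v=a_+^2$ and $w^*=\pa{(a'_-)^4,\cdot\,}$. Then $w^*(c(a)v)=\pa{x_+,c(a)}=0$. So, if $\Pi$ is the spectral projector of $\rho(a)$ for $\lambda$,
\begin{equation}\label{scalar}
(\rho(a)-\lambda)\,\Pi=0.
\end{equation}

For $g=b$ and $\mu=1$, take $v=b_+b_-$ and $w^*=\pa{(b'_+b'_-)^2,\cdot\,}$. Then $w^*(c(b)v)=\pa{y,c(b)}\ne0$. So the product of $\rho(b)-1$ with the spectral projector of $\rho(b)$ for $1$ is non-zero. This product is zero on $W$ and on the quotient $V$, so it lies in $\nn$. It kills the eigenvectors of $b_V$ other than $b_+b_-$, and its image is spanned by $(b'_+b'_-)^2$. It is therefore a non-zero multiple of $y$. Spectral projectors are polynomials in the matrix, so there is $G\in\PP_8$ with
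$$G(\rho(b))=y\in\nn.$$

\emph{Step 3: a deformation of $\rho$.} Regard $x_-$ as an element of $\nn$. We claim that $a\otimes x_-$, which is non-zero in $H_1(\Sigma;\nn)$, remains non-zero in $H_1(\Sigma;\gl)$. The kernel of the map between these two groups is the image of $H_2(\Sigma;\gl/\nn)$, which is zero if $\Sigma$ has boundary.

If $\Sigma$ is closed, Poincar\'e duality identifies this kernel with the image of the connecting map $H^0(\pi;\gl/\nn)\to H^1(\pi;\nn)$. The modules $V$ and $W$ are irreducible and not isomorphic. So an invariant element of $\gl/\nn$ has zero block in $\Hom(W,V)$ and is a combination of $\Id_V$ and $\Id_W$. The connecting map sends $\Id_V$ and $\Id_W$ to the classes of $c$ and $-c$. The claim follows from the additional requirement in Step 1.

By Proposition~\ref{homology}(a) there is a cocycle $\xi\colon\pi\to\gl$ with
\begin{equation}\label{xi}
\tr\bigl(x_-\,\xi(a)\bigr)\ne0.
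\end{equation}
There is an analytic path $\rho_t$ in $R_8$ with $\rho_t(g)=\bigl(1+t\,\xi(g)+O(t^2)\bigr)\rho(g)$. This is clear when $\pi$ is free. When $\Sigma$ is closed, we use that $R_8$ is a manifold, with the cocycles as tangent space, near any representation whose commutant consists of scalars \cite{G1}. This applies to $\rho$. Indeed, a commuting endomorphism preserves $W$ and acts by scalars on $W$ and on the quotient $V$. The two scalars agree because the class of $c$ is not zero, and what is left lies in $\Hom_\pi(V,W)=0$.

\emph{Step 4: the limit.} For small $t$, let $\Pi_t$ be the spectral projector of $\rho_t(a)$ for its two eigenvalues near $\lambda$. It is analytic in $t$. For $t\ne0$, choose $F_t\in\PP_8$ with
$$F_t(\rho_t(a))=t^{-1}\,\Pi_t\,(\rho_t(a)-\lambda)\,\Pi_t.$$
By \eqref{scalar} and the product rule, this converges to $X=\lambda\,\Pi\,\xi(a)\,\Pi$ as $t\to0$.

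The projector $\Pi$ induces on $W$ the spectral projector onto $(a'_+)^4$, and on the quotient $V$ the spectral projector onto $a_+^2$. These are $(a'_+)^4\pa{(a'_-)^4,\cdot\,}$ and $a_+^2\pa{a_-^2,\cdot\,}$. So the block of $X$ in $\Hom(W,V)$ is $\kappa\,x_+$, where $\kappa=\lambda\tr(x_-\xi(a))$. By \eqref{xi}, $\kappa\ne0$.

Since $\rho(g)\,y\,\rho(g)^{-1}=gy$ lies in $\nn$, no other block of $X$ contributes to the trace of the product. Hence
$$\lim_{t\to0}\tau_g(\rho_t,F_t,G)=\tr(X\cdot gy)=\kappa\,\pa{x_+,gy}$$
for every $g\in\Cr(a,b)$. By Lemma~\ref{sign}, it remains only to divide $F_t$ by $\kappa$ or by $-\kappa$.
\end{proof}

\section{Cyclic words and traces}\label{words}

\subsection{Traces determine conjugacy classes}

We quote two theorems.

\begin{theo}[Gr\"unbaum and Moore \cite{GM}; see also \cite{P}]\label{deck}
Let $f,f'$ be functions from $\Z/L$ to the non-negative integers. Suppose that
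$$\sum_{t\in\Z/L}f(t+t_1)\cdots f(t+t_j)=\sum_{t\in\Z/L}f'(t+t_1)\cdots f'(t+t_j)$$
for all $j\le6$ and all $t_1,\dots,t_j\in\Z/L$. Then $f'$ is a translate of $f$.
\end{theo}

\begin{theo}[Louder and Touikan \cite{LT}]\label{tower}
Two non-conjugate elements of a closed orientable surface group of genus at least two have non-conjugate images under some homomorphism to a free group.
\end{theo}

Theorem~\ref{tower} is proved in \cite{LT} for all towers over free groups. A closed surface group is such a tower, with one floor, by means of its retraction onto a one-holed torus.

Given a matrix $M_z$ for each letter $z$ of an alphabet, and a word $w=z_1\cdots z_L$, write $M_w=M_{z_1}\cdots M_{z_L}$. In the next lemma no relation is imposed between the matrices of different letters.

\begin{lem}\label{six}
Let $u,v$ be words of the same length $L$. If $\tr M_u=\tr M_v$ for all choices of complex $6\times6$ matrices $M_z$, then $u$ and $v$ are equal as cyclic words.
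\end{lem}
\begin{proof}
We may assume that $L\ge2$. Fix $j$ with $2\le j\le6$. With indeterminates $d_i$ and $e_{z,i}$, and elementary matrices $E_{i,i'}$ whose indices are taken modulo $j$, put
$$M_z=\sum_{i=1}^j\bigl(d_i\,E_{i,i}+e_{z,i}\,E_{i-1,i}\bigr),$$
and complete this with zeros to size six.

The trace of $M_u$ is a sum over closed walks of length $L$ on $\Z/j$. Let $z_1,\dots,z_j$ be letters, and let $m_i\ge0$ satisfy $\sum(m_i+1)=L$. A walk contributing to the monomial $\prod_ie_{z_i,i}\,d_i^{m_i}$ goes around $\Z/j$ once and rests $m_i$ times at $i$. It is determined by the position at which it enters $1$. So the coefficient of this monomial is the number of $t\in\Z/L$ such that the letters of $u$ in the positions
$$t,\quad t+(m_1+1),\quad t+(m_1+1)+(m_2+1),\quad\dots$$
are $z_1,z_2,z_3,\dots$. Thus every pattern of between two and six letters, with prescribed gaps, occurs equally often in the cyclic words $u$ and $v$. By summation, so does every single letter.

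Number the letters $1,2,3,\dots$, and regard $u$ and $v$ as functions on $\Z/L$. Each sum in Theorem~\ref{deck} is a fixed linear combination of these numbers of occurrences, so that theorem applies.
\end{proof}

We now double the dimension in order to make a generator and its inverse behave as independent letters.

\begin{theo}\label{traces}
If $u,v\in\pi$ have the same trace in every representation $\pi\to\SL_{12}(\C)$, then they are conjugate.
\end{theo}
\begin{proof}
By Theorem~\ref{tower}, it is enough to treat a finitely generated free group. Send one generator to $\mathrm{diag}(t,t,t^{-2},1,\dots,1)$ and the others to the identity. This shows that the generator has the same exponent sum in $u$ and in $v$. We may therefore multiply the images of the generators by arbitrary non-zero scalars, so the traces agree for all representations in $\GL_{12}(\C)$.

Take $u$ and $v$ cyclically reduced. Assign distinct lines in $\C^2$ to the letters, that is, to the generators and their inverses. Let $N_z$ be the projector onto the line of $z$ along the line of $z^{-1}$. Then $N_z+N_{z^{-1}}=1$, and $N_zN_{z'}=0$ exactly when $z'=z^{-1}$. The projectors have rank one, so $\tr N_w\ne0$ for every cyclically reduced word $w$.

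Choose an invertible $6\times6$ matrix $M_z$ for each letter, independently, and put
$$\rho_t(z)=t\,M_z\otimes N_z+t^{-1}\,(M_{z^{-1}})^{-1}\otimes N_{z^{-1}}.$$
Then $\rho_t(z)\rho_t(z^{-1})=1$, so $\rho_t$ is a representation in $\GL_{12}(\C)$. For a word $w$ of length $L$, the trace of $\rho_t(w)$ is a Laurent polynomial in $t$ of degree at most $L$. The coefficient of $t^L$ is $\tr M_w\cdot\tr N_w$.

Taking every $M_z=1$, we find that $u$ and $v$ have the same length and that $\tr N_u=\tr N_v\ne0$. It follows that $\tr M_u=\tr M_v$ for all invertible $M_z$, and by continuity for all $M_z$. Apply Lemma~\ref{six}.
\end{proof}

\subsection{Traces determine crossings}

\begin{lem}\label{zigzag}
Let $g,g'\in\Cr(a,b)$. Suppose that $a^igb^jg^{-1}$ is conjugate to $a^ig'b^jg'^{-1}$ for all $i,j\ge1$. Then $g'\in\pa{a_0}\,g\,\pa{b_0}$.
\end{lem}
\begin{proof}
Fix a hyperbolic metric and an integer $m\ge1$ with $m\ell(b)\ne\ell(a)$. Take $j=mi$, with $i$ large. Consider the loop which starts at the intersection point given by $g$, runs $i$ times along the geodesic of $a$, and then runs $j$ times along that of $b$. It lifts to a broken geodesic $\Gamma$. The sides of $\Gamma$ lie alternately on translates of $A_a$ and of $A_b$, and have lengths $i\ell(a)$ and $j\ell(b)$. The angles are non-zero and do not depend on $i$. So for large $i$ the path $\Gamma$ is a quasi-geodesic, with constants independent of $i$.

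By hypothesis, the loop defined by $g'$ has a lift $\Gamma'$ with the same ordered pair of endpoints. Hence $\Gamma$ and $\Gamma'$ follow each other, in the same direction, within a distance $D$ independent of $i$.

By discreteness there is $D'$, which we take large compared with $D$, such that two lines of $\pi A_a\cup\pi A_b$ which stay within distance $D$ along a length $D'$ are equal. A side of $\Gamma$ is close to a bounded number of sides of $\Gamma'$. For large $i$ it is therefore close to one of them along a length $D'$, and the two sides lie on the same line. The same holds with $\Gamma$ and $\Gamma'$ exchanged. So the two paths run along the same lines in the same order. Their corners are the intersections of consecutive lines, and thus $\Gamma=\Gamma'$.

The two kinds of sides have different lengths. Consider a side of length $i\ell(a)$ and the side which follows it. The ordered pair of lines containing them is a translate of $(A_a,gA_b)$, and also of $(A_a,g'A_b)$. The stabilizers of $A_a$ and $A_b$ are $\pa{a_0}$ and $\pa{b_0}$, which gives the result.
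\end{proof}

\begin{prop}\label{distinct}
If $g,g'\in\Cr(a,b)$ have different images in $\Cr(a_0,b_0)$, then $\tau_g$ and $\tau_{g'}$ are different functions on $R_{12}\times\PP_{12}\times\PP_{12}$.
\end{prop}
\begin{proof}
Suppose that they are equal. Given $\sigma\in R_{12}$ and $i,j\ge1$, choose $F,G\in\PP_{12}$ with $F(\sigma(a))=\sigma(a)^i$ and $G(\sigma(b))=\sigma(b)^j$. By \eqref{tau}, the elements $a^igb^jg^{-1}$ and $a^ig'b^jg'^{-1}$ have the same trace under $\sigma$. They are conjugate by Theorem~\ref{traces}, and Lemma~\ref{zigzag} gives a contradiction.
\end{proof}

\section{The equations}\label{equations}

Consider the variety
$$\mathcal{Y}=(R_8\times\PP_8\times\PP_8)\times(R_{12}\times\PP_{12}\times\PP_{12}),$$
whose points we write as $(\rho,F,G;\sigma,F',G')$. Each $R_n$ is absolutely irreducible and rational over $\Q$. This is clear for a free group, and for a closed surface group it is the theorem of Rapinchuk, Benyash-Krivetz and Chernousov \cite{RBC}. So the real points of $R_n$ are Zariski dense, and the function field of $\mathcal{Y}$ over $\Q$ has the form $K=\Q(t_1,\dots,t_N)$.

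For $a,b\in\pi$ and $m,k\ge0$, define regular functions on $\mathcal{Y}$ by
\begin{align*}
B_m(a,b)&=\sum_{g\in\Cr(a,b)}\eps(g)\,\tau_g(\rho,F,G)\,\tau_g(\sigma,F',G')^m,\\
D_k(a,b)&=\det\bigl(B_{i+j}(a,b)\bigr)_{0\le i,j\le k}.
\end{align*}
The $B_m$ are the moments of a finite measure. The factor of rank twelve gives the positions of its atoms, and the factor of rank eight gives their masses.

\begin{prop}\label{hankel}
$D_k(a,b)=0$ in $K$ if and only if $\iota(a,b)\le k$.
\end{prop}
\begin{proof}
Write $\theta_g=\tau_g(\sigma,F',G')$. At any point of $\mathcal{Y}$, the numbers $\theta_g$ take at most $\iota(a,b)$ values. The matrix $(B_{i+j})$ is a linear combination of the rank one matrices $(\theta_g^{\,i+j})$, so its rank is at most $\iota(a,b)$. This proves that $D_k(a,b)=0$ when $\iota(a,b)\le k$.

Suppose now that $\iota(a,b)>k$. By Proposition~\ref{distinct}, the irreducibility of $R_{12}$ and the density of its real points, we can fix a real $(\sigma,F',G')$ for which the $\theta_g$ take $\iota(a,b)$ different real values. Let $(\rho,F,G)$ run through the sequence of Proposition~\ref{limit}. Then $B_m(a,b)$ converges to $\sum_gw_g\theta_g^m$, with every $w_g>0$. The limit of $(B_{i+j})$ is the matrix of the quadratic form
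$$f\longmapsto\sum_gw_g\,f(\theta_g)^2$$
on real polynomials $f$ of degree at most $k$. This form is positive definite, because a non-zero $f$ has at most $k$ roots. So $D_k(a,b)$ does not vanish identically on $\mathcal{Y}$.
\end{proof}

\begin{theo}\label{main}
For each $k\ge0$ there are a representation $\Phi_k\colon\pi\to\GL_d(\R)$ and a real polynomial $P_k$ in the entries of two $d\times d$ matrices such that, for all $a,b\in\pi$,
$$\iota(a,b)\le k\quad\text{if and only if}\quad P_k(\Phi_k(a),\Phi_k(b))=0.$$
Both are defined over $K$, and $d\le C(k+1)^{144}$, where $C$ depends only on $\Sigma$.
\end{theo}
\begin{proof}
Let $(\rho,F,G;\sigma,F',G')$ now be the generic point of $\mathcal{Y}$, with coordinates in $K$. Let $E_m$ be the tensor product of $\End(K^8)$ with the space of symmetric tensors in $\End(K^{12})^{\otimes m}$. Conjugation through $\rho$ and $\sigma$, together with the product of the trace forms, makes $E_m$ an orthogonal module over $K$. The vectors
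$$x_m(a)=F(\rho(a))\otimes F'(\sigma(a))^{\otimes m},\qquad y_m(b)=G(\rho(b))\otimes G'(\sigma(b))^{\otimes m}$$
are fixed by $a$ and by $b$ respectively, and $B_m(a,b)=I(a,x_m(a);b,y_m(b))$. Choose cocycles $c_1,\dots,c_q$ which represent a basis of $H^1(\pi;E_m)$. By Proposition~\ref{homology}(c),
\begin{equation}\label{formula}
B_m(a,b)=\sum_{\mu,\nu}\omega_{\mu\nu}\,\pa{x_m(a),c_\mu(a)}\,\pa{y_m(b),c_\nu(b)},
\end{equation}
where the constants $\omega_{\mu\nu}\in K$ do not depend on $a$ and $b$.

By the cocycle identity, the rule
$$a\cdot(x,r_1,\dots,r_q)=\Bigl(ax+\sum_\mu r_\mu c_\mu(a),\,r_1,\dots,r_q\Bigr)$$
defines a representation of $\pi$ on $E_m\oplus K^q$. The coordinates of the vectors $c_\mu(a)$ are among its matrix entries. Let $\Phi_k$ be the direct sum of $\rho$, $\sigma$ and these representations for $0\le m\le2k$.

By \eqref{formula}, each $B_m(a,b)$ with $m\le2k$ is a fixed polynomial over $K$ in the entries of $\Phi_k(a)$ and $\Phi_k(b)$. Hence so is $D_k(a,b)$. Call this polynomial $P_k$, apply Proposition~\ref{hankel}, and embed $K$ in $\R$ by choosing $N$ algebraically independent real numbers.

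Finally, $\dim E_m\le64(m+1)^{143}$, and $q$ is at most $\dim E_m$ times the number of generators of $\pi$. This gives the bound on $d$.
\end{proof}

Since $\iota(a,a)=2s(a)$, we obtain the following.

\begin{cory}\label{simple}
An element $a\in\pi$ satisfies $s(a)\le k$ if and only if $P_{2k}(\Phi_{2k}(a),\Phi_{2k}(a))=0$. In particular, $a$ is a power of a simple curve if and only if $P_0(\Phi_0(a),\Phi_0(a))=0$.
\end{cory}

\section{Applications}\label{applications}

\subsection{The converse of Goldman's result}

\begin{theo}\label{converse}
Let $n\ge8$. Two elements $a,b\in\pi$ have disjoint free homotopy representatives if and only if $\{\tr a^i,\tr b^j\}=0$ on $R_n$ for $1\le i,j\le8$. In particular, $a$ is a power of a simple curve if and only if the functions $\tr a,\tr a^2,\dots,\tr a^8$ Poisson commute.
\end{theo}
\begin{proof}
Disjoint representatives exist exactly when $\Cr(a,b)$ is empty, and in that case the brackets vanish by \eqref{goldman}.

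Conversely, suppose that the brackets vanish. Evaluating at the trivial representation gives $\sum_g\eps(g)=0$. Evaluating at the direct sum of $\rho\in R_8$ and a trivial representation then gives $\sum_g\eps(g)\tau_g(\rho,F,G)=0$ for all $F,G\in\PP_8$. By Proposition~\ref{limit}, this is impossible unless $\Cr(a,b)$ is empty.
\end{proof}

Powers cannot be left out of Theorem~\ref{converse}, since Chas \cite{Ch} found intersecting curves with $[a,b]=0$. Some condition on the rank is also necessary.

\begin{ex}\label{pants}
Let $\Sigma$ be a pair of pants, with boundary curves $u$, $v$ and $uv$. In rank two, every trace function is a polynomial in the traces of these three curves, their determinants and the inverses of their determinants. All these functions Poisson commute, because the boundary curves are simple and disjoint. So Theorem~\ref{converse} is false for $n=2$. Theorem~\ref{traces} also fails in rank two, where $u^2v^2uv$ and $u^2vuv^2$ always have the same trace.
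\end{ex}

\subsection{Finite quotients}

Fix $\Sigma$, $k$ and a finite set of generators of $\pi$. Constants will depend only on these data. In this subsection and the next we use the usual specialization arguments for linear groups; compare \cite{LLM,LL}.

There is a non-zero $\Delta\in\Z[t_1,\dots,t_N]$ such that the ring $\Lambda=\Z[t_1,\dots,t_N][1/\Delta]$ contains the coefficients of $P_k$ and the entries of $\Phi_k$ on the generators and their inverses.

\begin{lem}\label{size}
Let $a,b$ be words of length at most $L$, where $L\ge2$. Let $\delta\in\Lambda$ be either $D_k(a,b)$ or $\tr\sigma(a)-\tr\sigma(b)$. There is $e\ge1$ such that $Q=\Delta^e\delta$ is an integer polynomial divisible by $\Delta$, of degree $O(L)$, whose coefficients have absolute values adding up to at most $\exp(O(L))$.
\end{lem}
\begin{proof}
The element $\delta$ is a fixed polynomial in the entries of two products of at most $L$ matrices, taken from a fixed finite set. Clear the denominators. Degrees add under multiplication, and the sum of the absolute values of the coefficients is submultiplicative.
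\end{proof}

\begin{theo}\label{quotients}
There is a constant $C$ with the following property. Let $a,b$ be words of length at most $L$, where $L\ge2$.
\begin{enumerate}[(1)]
\item If $\iota(a,b)>k$, then $\pi$ has a quotient of order at most $L^C$ in which the image of $(a,b)$ differs from the image of every pair $(a',b')$ with $\iota(a',b')\le k$.
\item If $s(a)>k$, then $\pi$ has a quotient of order at most $L^C$ in which the image of $a$ differs from the image of every $a'$ with $s(a')\le k$.
\item If $a$ and $b$ are not conjugate, then they have non-conjugate images in a quotient of order at most $L^C$.
\end{enumerate}
\end{theo}
\begin{proof}
For (1) take $\delta=D_k(a,b)$, and for (3) take $\delta=\tr\sigma(a)-\tr\sigma(b)$. The polynomial $Q$ of Lemma~\ref{size} is non-zero, by Proposition~\ref{hankel} or by Theorem~\ref{traces}. So $Q(z)\ne0$ for some $z\in\{0,1,\dots,\deg Q\}^N$, and $\log|Q(z)|=O(L\log L)$. By Chebyshev's lower bound for the product of the primes up to a given size, some prime $p=O(L\log L)$ does not divide $Q(z)$.

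Evaluation at $z$ modulo $p$ is then a ring homomorphism $\Lambda\to\F_p$ which does not kill $\delta$. It turns $\Phi_k$ into a homomorphism from $\pi$ to $\GL_d(\F_p)$, a group of order at most $p^{d^2}$. In case (1), the reduction of $P_k$ is non-zero on the image of $(a,b)$ and zero on the image of every pair with $\iota\le k$. In case (3), the blocks coming from $\sigma$ have different traces.

Statement (2) is (1) for the pair $(a,a)$, with $2k$ in place of $k$.
\end{proof}

For $k=0$, statement (2) is a polynomial bound for the separability of simple curves, whose qualitative form is due to Boggi \cite{Bo}. That (3) would follow from a result such as Theorem~\ref{traces} was observed in \cite{LLM}.

\subsection{An algorithm}

\begin{theo}\label{algorithm}
There is a randomized algorithm which, given $L$ and then two words $a,b$ of length at most $L$, decides whether $\iota(a,b)\le k$. It reads each word once from left to right and keeps $O(\log L)$ bits. For each letter it performs a bounded number of operations modulo a prime of $O(\log L)$ bits. It never errs when $\iota(a,b)\le k$, and otherwise it errs with probability $O(1/L)$. The same holds for the condition $s(a)\le k$, and for conjugacy.
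\end{theo}
\begin{proof}
Choose a prime $p$ uniformly in $[L^3,2L^3]$, and then a point $z$ uniformly in $\F_p^N$. If $\Delta(z)=0$, answer yes. Otherwise evaluate the matrices of the generators at $z$, and multiply them as the letters arrive. Answer yes if and only if $P_k$ vanishes on the two products.

If $\iota(a,b)\le k$, the answer is always yes. If not, a wrong answer requires $Q(z)=0$, where $Q\ne0$ is the polynomial of Lemma~\ref{size}. A given non-zero coefficient of $Q$ has $O(L)$ prime factors, while the number of available primes has order $L^3/\log L$. If $p$ is not one of those factors, then $Q(z)=0$ with probability $O(L/p)$, by the Schwartz--Zippel lemma. The other two conditions are treated in the same way.
\end{proof}

The words need not be reduced. They may also be given by straight-line programs, that is, by $r$ successive multiplications starting from the generators and their inverses. Then one may take $L=2^r$, and the same test runs in time polynomial in $r$, although the curves may be exponentially long.

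\subsection{Open problems}

We do not expect the ranks eight and twelve to be optimal. Example~\ref{pants} excludes only ranks up to two.

\begin{proclama}{Question.}
Are Theorems \ref{converse} and \ref{traces} true in rank three?
\end{proclama}

The representation $\Phi_k$ has transcendental entries, and a specialization may create further zeros of $P_k$.

\begin{proclama}{Question.}
Can the representation in Theorem~\ref{main} be chosen with integer entries?
\end{proclama}

Like the condition in Turaev's question, our equations do not distinguish a simple curve from its powers.

\begin{proclama}{Question.}
Do the simple curves themselves form an algebraic set in some finite dimensional representation?
\end{proclama}

\appendix
\section{Homology with local coefficients}\label{local}

Let $\widetilde\Sigma$ be the universal cover of $\Sigma$, and let $E$ be a finite dimensional $\pi$-module over a field. The groups $H_*(\Sigma;E)$ are computed from the chains of $\widetilde\Sigma$ tensored with $E$, modulo the relations $g\gamma\otimes gx=\gamma\otimes x$. If $ax=x$ and $\gamma$ is a path from a point $o$ to $ao$, then $\gamma\otimes x$ is a cycle. Its class does not depend on $o$ or on $\gamma$, and this class is $a\otimes x$.

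\begin{proof}[Proof of Proposition \ref{homology}]
The surface is aspherical, so the cohomology of the dual complex is $H^*(\pi;E^*)$. A cocycle $c$ with values in $E^*$ takes the value $c(a)(x)$ on $a\otimes x$. The form identifies $E^*$ with $E$, which gives (a).

For paths $\gamma,\gamma'$ whose projections are in general position, put
$$(\gamma\otimes x)\cdot(\gamma'\otimes y)=\sum_{g\in\pi}(\gamma\cdot g\gamma')\,\pa{x,gy},$$
where $\gamma\cdot g\gamma'$ is the algebraic intersection number in $\widetilde\Sigma$. This is the usual intersection pairing with local coefficients, and on cycles it depends only on the homology classes. It is alternating because $\pa{\ ,\ }$ is symmetric.

If $a$ or $b$ is trivial, the corresponding class is zero. Otherwise take for $\gamma$ and $\gamma'$ fundamental segments of $A_a$ and $A_b$, with generic endpoints. If the two closed geodesics have the same image, push the second slightly to one side; the surface is oriented, so lifts which coincided become disjoint. Each crossing has exactly one representative $g$ for which $\gamma$ meets $g\gamma'$, and there are no other intersections. The sum is therefore $I(a,x;b,y)$, which proves (b).

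Let $e_1,\dots,e_q$ be the basis of $H_1(\Sigma;E)$ dual to $c_1,\dots,c_q$. By (a), $a\otimes x=\sum_\mu\pa{x,c_\mu(a)}\,e_\mu$. So (c) follows from (b), with $\omega_{\mu\nu}=e_\mu\cdot e_\nu$.
\end{proof}

\end{document}
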